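\documentclass[10pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fo}{{\mathfrak o}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Fr}{Fr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Counting points in subexponential time}
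\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a deterministic algorithm which computes the zeta function of a
subvariety of $\A^n$ over $\F_q$, cut out by equations of degree at most $d$,
in time $(2\log q)^{d^c}$, where $c$ depends only on $n$. It follows that in
each fixed dimension, zeta functions can be computed in time subexponential in
the length of the input, with no restriction on the degree or the
characteristic.
\end{abstract}

\maketitle

Suppose that $X\subset \A^n$ is defined by polynomials of degree at most $d$
over a finite field $\F_q$ of characteristic $p$. Its zeta function
$$Z(X,T)=\exp\Big(\sum_{i\ge 1}\#X(\F_{q^i})\frac{T^i}{i}\Big)$$
is rational, and one would like to know how quickly it can be found; see Wan
\cite{wan} for a survey. When $n$ is fixed, an equation takes about
$\Lambda=d^n\log q$ bits to write down. There are two known approaches. The
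$p$-adic algorithm of Lauder and Wan \cite{lw} works in any dimension and is
polynomial in $d$, but it is exponential in $\log p$. Harvey \cite{harvey}
lowered the dependence on $p$ to roughly $p^{1/2}$. The $\ell$-adic algorithms
of Schoof \cite{schoof}, Pila \cite{pila}, and Adleman and Huang \cite{ah} are
polynomial in $\log q$, but they apply to curves and abelian varieties. For
plane curves with ordinary singularities, Huang and Ierardi \cite{hi} have a
randomized algorithm which takes time $(\log q)^{d^{O(1)}}$. Beyond this,
there is the work of Edixhoven, Couveignes and their collaborators on modular
forms \cite{ec}, and a recent randomized algorithm of Saxena and Venkatesh
\cite{sv} for the reductions of one fixed smooth projective surface over $\Q$.
For $n\ge 3$, all the published bounds for general $X$ that we know of are
exponential in $\Lambda$.

We show here that a bound of Huang--Ierardi type holds in every dimension, for
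arbitrary singularities, and without randomness. More precisely, by
theorem~\ref{thm:main}, $Z(X,T)$ can be computed in
$$(2\log q)^{d^c}$$
bit operations, where $c$ depends only on $n$. The degree is part of the input:
there are no constants or precomputed data depending on $d$, and no exceptional
primes. This uniformity leads to theorem~\ref{thm:subexp}, which says that
$Z(X,T)$ can always be computed in time $\exp(O(\Lambda^{1-\epsilon}))$, for
some $\epsilon>0$ depending only on $n$. The algorithm runs in polynomial time
when $d$ is bounded. We do not obtain a bound which is polynomial in $d$ and
$\log q$ together, and this remains open even for curves.

The strategy is to fibre $X$ repeatedly by punctured lines, and to push the
sheaf $\F_\ell$ down to a point. This d\'evissage goes back to Artin, and our
use of cohomology relative to a section follows Nori \cite{nori}. The idea of
making such a computation effective by listing torsors appears in
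\cite{jin, levrat, mo}. The difficulty is to list them at a cost which is
polynomial in $\ell$. We do this in theorem~\ref{thm:covers}, directly over a
function field of characteristic $p$. Each branch point is doubled, so that the
covers can be written down as power series by Harbater's patching
\cite{harbater}; these are the Harbater--Mumford covers of Fried \cite{fried}.
The series are converted to algebraic equations, and then the extra branch
points are sent to infinity. The method of finding a Hurwitz family by
deforming a degenerate cover is due to Couveignes \cite{couveignes}. What we
need in addition is a single one parameter family which reaches every cover,
and a polynomial bound for the degrees of its equations. The field $\C$ is used
to prove these two facts, but it does not enter the algorithm, and $X$ need not
lift to characteristic zero.

\section{Finite \'etale schemes}

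The integer $n\ge 1$ is fixed throughout. The letter $c$ denotes a positive
constant depending only on $n$, which may change from one statement to the
next, and logarithms are to base $2$. The field $k=\F_q$ is presented by an
irreducible polynomial over $\F_p$. The symbol $K$ stands for a field of
rational functions over $k$, with the number of variables bounded in terms
of $n$.

A matrix over $K$ has {\em size} at most $S$ if it has at most $S$ rows and
columns, and its entries are written over a common denominator, with the
numerators and the denominator of degree at most $S$. A finite \'etale
$K$-scheme $Y$ is specified by the multiplication table of $\OO(Y)$ in some
basis, and a morphism by its matrix, so these have sizes as well. We call a
construction {\em polynomial} if there is a deterministic algorithm with the
following property. Given an input of size at most $S$, where $S\ge 2$ and
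$p>S^c$, it returns an output of size at most $S^c$ after at most
$(S\log q)^c$ bit operations. Note that a lower bound on $p$ is built into
this definition.

A composite of a bounded number of polynomial constructions is polynomial.
Finding kernels, images and solutions of linear systems over $K$ is
polynomial, because the intermediate results of fraction free elimination are
minors of the input \cite{bareiss}. A sum or product of polynomially many
matrices is also polynomial, since the degrees add. We never factor a
polynomial; this is the reason for working with \'etale algebras rather than
fields.

It is convenient to identify $Y$ with the finite Galois set $Y(\bar K)$.
Ordinary finite sets are viewed as constant schemes.

\begin{lemma}\label{lemma:sets}
The following constructions on finite \'etale $K$-schemes are polynomial: the
product of two schemes, equalizers, images, intersections and complements of
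subschemes, the quotient by an equivalence relation, and the recovery of a
morphism from its graph.
\end{lemma}

\begin{proof}
Products are tensor products, and subschemes correspond to ideals. The ideal
of an equalizer is generated by differences, that of an image is a kernel,
that of an intersection is a sum, and that of a complement is an annihilator.
The algebra of a quotient $Y/\Gamma$ is the equalizer of the two maps
$\OO(Y)\to\OO(\Gamma)$. A morphism is found from its graph by inverting the
first projection. All of this is linear algebra.
\end{proof}

Consequently, a subscheme can be constructed polynomially whenever its
$\bar K$-points are described by a first order formula of bounded length in
schemes and morphisms which are already known.

Next we need to specialize. Let $Y$ be finite \'etale of degree $N$ over
$K(x)$. After changing the basis of $\OO(Y)$ so that it contains $1$, and
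multiplying the other elements by a common denominator, we have a basis
$u_1,\ldots,u_N$ which spans a $K[x]$-algebra. Let $\Delta\in K[x]$ be its
discriminant, and let $u_i^\vee$ be the dual basis for the trace form. Given a
separable $h\in K[x]$, let $R$ be the ring obtained from $K[x]$ by inverting
the polynomials prime to $h$. Write $\tilde R$ for the integral closure of $R$
in $\OO(Y)$, and $J$ for the Jacobson radical of $\tilde R$. If $M=\sum Ru_i$
and $D=\deg\Delta$, then
$$hM\subseteq J\subseteq \tilde R\subseteq h^{-D}M$$

\begin{lemma}\label{lemma:closure}
The construction of the $K$-subspaces $J/hM$ and $\tilde R/hM$ of
$h^{-D}M/hM$ is polynomial.
\end{lemma}

\begin{proof}
The derivation $\theta=(h/h')\,d/dx$ extends uniquely to $\OO(Y)$. The
elements $\theta(u_i)$ are found by applying the Leibniz rule to the
multiplication table, and solving the resulting linear system. Let $v$ be a
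place of $Y$ above $h$, with ramification index $e$. Since $N<p$, the
completion is $\kappa((z))$, where $\kappa/K$ is separable and $x-a$ is a
constant multiple of $z^e$ for a root $a$ of $h$. Thus
$\theta=(1+O(z))(z/e)\,d/dz$, and
\begin{equation}\label{eq:theta}
v\Big(\theta f-\frac{v(f)}{e}f\Big)>v(f)
\end{equation}
whenever $v(f)$ is finite. Let
$$\Theta=\prod_\alpha(\theta-\alpha)$$
where $\alpha$ runs over the fractions in $(0,D+1]$ with denominator at most
$N$. As $p>2(D+1)N^2$, the fractions in $[-D-1,D+1]$ with denominator at most
$N$ remain distinct modulo $p$. Suppose that $f\in h^{-D}M$. If $v(f)\le 0$,
then \eqref{eq:theta} gives $v(\Theta f)=v(f)$. If $v(f)>0$, then applying
the factors $\theta-1/e,\theta-2/e,\ldots$ in this order shows that
$v(\Theta f)\ge (D+1)e$. Since $h^{D+1}\tilde R\subseteq hM$, we conclude that
$f\in J$ if and only if $\Theta f\in hM$. In the same way, $f\in\tilde R$ if
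and only if $\theta\Theta f\in hM$. So the two subspaces are the kernels of
the $K$-linear maps
$$\Theta,\ \theta\Theta: h^{-D}M/hM\to h^{-2D}M/hM$$
To get the matrices, one applies polynomially many first order operators to
each basis vector. If the denominators are kept as powers of a single
polynomial, then each application raises the degrees by a fixed polynomial
amount.
\end{proof}

We set $Y|_{h=0}=\Spec \tilde R/J$, and define $Y|_{x=\infty}$ by using the
coordinate $1/x$. This is a finite \'etale $K$-scheme, which is functorial in
$Y$, and whose formation commutes with algebraic extension of $K$. By the
lemma, it can be constructed polynomially, as can the induced morphisms. When
$Y$ is unramified along $h$, it is the usual fibre.

Let $\pi_0(Y)$ be the spectrum of the algebra of elements of $\OO(Y)$ which
are algebraic over $K$. Its $\bar K$-points are the components of
$Y\otimes\bar K$.

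\begin{lemma}\label{lemma:pi0}
The construction of $\pi_0(Y)$, and of the map $Y\to\pi_0(Y)\otimes K(x)$, is
polynomial.
\end{lemma}

\begin{proof}
Suppose that the multiplication table of the $u_i$ has degree at most $S$ in
$x$. Then $x^{-S}u_i$ is integral at infinity. So if $f$ is algebraic over
$K$, then $\Tr(fu_i)$ is a polynomial in $x$ of degree at most $S$. In other
words, $f$ lies in the $K$-span $V$ of the elements $x^ju_i^\vee$ with
$0\le j\le S$. On each component of $Y\otimes \bar K$, the polar divisor of an
element of $V$ has polynomially bounded degree, which is therefore less than
$p$. Such an element cannot be a nonconstant $p$th power. It follows that
$\OO(\pi_0(Y))$ is the kernel of $d/dx$ on $V$.
\end{proof}

\begin{rmk}\label{rmk:char0}
The bounds on sizes in this section come from Cramer's rule. They remain valid
when $k$ is replaced by $\C$, and then no condition on $p$ is needed.
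\end{rmk}

\section{Algebraic power series}

An algebra generated by algebraic power series can be recovered from their
truncations, once bounds for the degrees are known.

\begin{lemma}\label{lemma:series}
Let $A$ be a finite \'etale $K$-algebra of size at most $S$. Let
$v_1,\ldots,v_m\in A[[x,t]]$, with $m\le S$, and let $B$ be the
$K(x,t)$-algebra that they generate in $A\otimes\Frac K[[x,t]]$. Assume that
\begin{enumerate}
\item $\dim B\le S$,
\item each $v_i$ is a root of a nonzero polynomial in $K[x,t,y]$ of degree at
most $S$ in $x,t,y$,
\item the truncation of $v_i$ at any order $j$ can be constructed polynomially
in $S+j$.
\end{enumerate}
Then $B$ is \'etale, and the construction of $B$, together with its elements
$v_i$, is polynomial.
\end{lemma}

\begin{proof}
The algebra $B$ is reduced of dimension less than $p$, so it is \'etale. Say
that $f\in B$ has {\em weight} at most $w$, if it is integral over $K[x,t]$,
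and $v(f)\ge -w$ for each valuation $v$ extending $-\deg$. Weights add under
multiplication. The $j$th coefficient of the characteristic polynomial of such
an $f$, on $B$ or on any factor of $B$, is a polynomial of degree at most $jw$.

Let $b\in K[x,t]$ be the product of the leading coefficients in $y$ of the
polynomials in (2). Then $b$ and the $bv_i$ have weight at most $S^2$. So if
$\mu$ is a monomial of degree at most $2S$ in the $v_i$, then $b^{2S}\mu$ has
weight at most $w=2S^3$. These monomials span $B$. Consider a list
$\mu_1,\mu_2,\ldots$ of at most $S+1$ of them. The linear relations among the
$\mu_i$ are the same as those among the rows of the matrix
$(\Tr(b^{4S}\mu_i\mu))_{i,\mu}$, which has rank at most $S$ and entries of
degree at most $2w$. So if there is a relation, there is one with polynomial
coefficients of degree at most $2Sw$.

Now let $f$ be any combination of the $\mu_i$ with coefficients of this kind.
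Then $b^{2S}f$ has weight at most $w'=(2S+1)w$. If $f\ne0$, choose a field
factor $A'$ of $A$ over which it is nonzero. The constant term of the minimal
polynomial of $b^{2S}f\in A'[[x,t]]$ is a nonzero polynomial of degree at most
$Sw'$, and it is divisible by $f$ in $A'[[x,t]]$. Hence $f$ vanishes to order
at most $Sw'$ at the origin. Therefore dependence can be decided, and a
relation found, by solving a linear system over $K$ of polynomial size. This
does not require knowledge of $b$.

Starting from $1$, multiply by the $v_i$ repeatedly, and keep a monomial when
it is independent of those already kept. This produces a basis of $B$
consisting of monomials of degree less than $S$. The multiplication table is
obtained by finding further relations of the same type.
\end{proof}

\section{Covers of the line}

Let $G$ be a group of order $\gamma$. A {\em framed torsor} on an open subset
of $\PP^1$ containing $0$ is a right $G$-torsor with a marked point above $0$.
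We recall the following result of Grothendieck \cite[exp XIII \S 2]{sga1} (see
also \cite{rw}). Suppose that $\gamma$ is invertible on a scheme $\cT$, and
that we are given $m\ge 1$ sections of $\PP^1_\cT$, which are disjoint from
each other and from $0$. Then the framed torsors on their complement, which
have no automorphisms, are represented by a finite \'etale $\cT$-scheme of
degree $\gamma^{m-1}$. We refer to it as the Hurwitz scheme.

Fix a finite \'etale $K$-algebra $E$, and a monic polynomial $\delta\in E[x]$
of degree $r$, such that $\delta(0)$ and the discriminant are units. Given a
point $\eta:E\to\bar K$, let $U_\eta\subseteq\A^1_{\bar K}$ be the complement
of the roots of $\delta$.

\begin{thm}\label{thm:covers}
Let $S$ bound the sizes of $E$ and $\delta$, and the numbers $\gamma$,
$\gamma^r$ and $r^r$. There is a construction, polynomial in $S$, of a finite
\'etale $E$-scheme $\Omega$, a finite \'etale scheme $P$ over
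$\Omega\otimes K(x)$ with a $G$-action, and a section $\Omega\to P|_{x=0}$,
with the following properties.
\begin{enumerate}
\item If $\omega\in\Omega(\bar K)$ lies over $\eta$, then $P_\omega$ is the
generic fibre of a framed torsor on $U_\eta$.
\item Every framed torsor on every $U_\eta$ occurs in this way.
\end{enumerate}
\end{thm}

The proof occupies the rest of the section. If $r=0$, then all torsors are
trivial because $p\nmid\gamma$. So assume that $r\ge1$.

Let $A$ be the \'etale $E$-algebra whose points over $\eta$ consist of
\begin{itemize}
\item an ordering $a_1,\ldots,a_r$ of the roots of $\delta$;
\item a primitive $\gamma$th root of unity $\zeta$;
\item a tuple $(g_1,\ldots,g_r)\in G^r$.
\end{itemize}
It can be constructed polynomially. Indeed, the splitting algebra of $\delta$
has a basis of $r!$ monomials in the $a_i$, and its structure constants are
universal polynomials of degree at most $r^2$ in the coefficients of $\delta$.

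Put $a_0=0$. Choose distinct integers $0<\nu_1,\ldots,\nu_r<p$, so that the
elements
\begin{equation}\label{eq:times}
\frac{a_j-a_i}{\nu_i}\quad (i\ge 1,\ j\ge 0,\ j\ne i),\qquad
\frac{a_j-a_i}{\nu_i-\nu_j}\quad (1\le i<j)
\end{equation}
are distinct at each point of $A$. At a given point, this amounts to the
nonvanishing of $O(r^4)$ nonzero linear forms in the $\nu_i$. We pick the
$\nu_i$ one at a time, in such a way that none of the forms becomes
identically zero. Each step excludes $O(r^4\dim A)$ values, so the search is
polynomial. Set
$$b_i=a_i+\nu_it,\qquad w_i=\frac{x-b_i}{x-a_i}=1-\frac{\nu_it}{x-a_i}$$
Then \eqref{eq:times} lists the nonzero values of $t$ for which two of the
points $0,a_i,b_i$ collide.

In the group ring $A[x,1/\delta][[t]][G]$, define
$$\varepsilon_{ij}=\frac1\gamma\sum_{m=0}^{\gamma-1}\zeta^{-jm}g_i^m,\qquad
W_i=\sum_{j=0}^{\gamma-1}w_i^{j/\gamma}\varepsilon_{ij}$$
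where the fractional powers are given by the binomial series.

\begin{lemma}\label{lemma:Phi}
There is a unique series $\Phi=1+\Phi_1t+\Phi_2t^2+\ldots$ in this ring, such
that $\Phi=1$ at $x=0$, each $\Phi_m$ is regular at $x=\infty$, and for each
$i$ the coefficients of $W_i^{-1}\Phi$ are regular at $a_i$. Its expansion in
$x$ and $t$ to order $j$ can be constructed polynomially in $S+j$.
\end{lemma}

\begin{proof}
Since $W_i\equiv1$ modulo $t$, the last condition expresses the polar part of
$\Phi_m$ at $a_i$ in terms of $\Phi_1,\ldots,\Phi_{m-1}$. The polar parts and
the value at $0$ determine $\Phi_m$. By induction, $\Phi_m$ is a homogeneous
polynomial of degree $m$ in the elements $1/(x-a_i)$ and $1/(a_i-a_j)$, with
coefficients built from $\zeta$ and the $g_i$. So the degrees occurring in its
partial fraction expansion grow linearly with $m$, and the recursion is
polynomial.
\end{proof}

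We now identify the group ring with the module of functions on $G$, and
multiply its elements {\em pointwise}, unless a factor is $W_i^{\pm1}$,
$\varepsilon_{ij}$ or an element of $G$. Let $B$ be the $K(x,t)$-algebra
generated by $A$ and the right translates $\Phi g\in A^G[[x,t]]$, for
$g\in G$. The group $G$ acts on $B$ by right translation.

In order to understand $B$, fix a $\bar K$-point of $A$. Let $\fo$ be the ring
of Witt vectors of $\bar K$, and choose an embedding $\fo\subset\C$. Lift the
$a_i$ to $\fo$, and lift $\zeta$ to a root of unity. The formulas above then
define $\Phi$ over $\fo$. Let $\cT$ be the $t$-line over $\fo$, with the
sections $0$ and \eqref{eq:times} removed. These sections are disjoint by the
choice of the $\nu_i$. Let $H\to\cT$ be the Hurwitz scheme for the $2r$
sections $a_i,b_i$, and let $\cP$ be the universal torsor.

We define a point of $H$ by patching. On the $t$-adic completion of
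$\PP^1_{\fo[[t]]}$, let $\cA$ be the sheaf which equals $\OO[G]$ away from the
$a_i$, and which equals
\begin{equation}\label{eq:patch}
\varepsilon_{i0}\OO[G]\oplus\bigoplus_{j=1}^{\gamma-1}
(x-a_i)w_i^{j/\gamma}\varepsilon_{ij}\OO[G]
\end{equation}
on $\A^1-\{a_m\mid m\ne 0,i\}$. The pointwise product adds the indices $j$
modulo $\gamma$, and $(x-a_i)w_i=x-b_i$. So $\cA$ is a locally free sheaf of
algebras with a $G$-action. After inverting $(x-a_i)(x-b_i)$, the algebra
\eqref{eq:patch} defines the $G$-torsor induced from the Kummer cover given by
$w_i^{1/\gamma}$. By Grothendieck's existence theorem \cite[5.1.4]{ega3},
$\cA$ comes from a finite flat cover of $\PP^1_{\fo[[t]]}$. This is a torsor
away from the $a_i$ and $b_i$, and it is framed by $1\in G$. We therefore get
a point
$$\sigma:\Spec\fo[[t]][1/t]\to H$$
For $\kappa=\bar K$ or $\C$, let $F_\kappa\subset\kappa((t))$ be the function
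field of the component of $H_\kappa$ containing $\sigma$. Let $\cB_\kappa$ be
the algebra of rational functions on $\cP$ over this component. It has
dimension at most $\gamma^{2r}$ over $\kappa(x,t)$. We embed it in
$(\Frac\kappa[[x,t]])^G$ by expanding at $x=t=0$.

\begin{lemma}\label{lemma:generate}
The series $\Phi$ lies in $\cB_\kappa$. As a function on the cover of
$\PP^1_{F_\kappa}$, it is characterized by the following conditions.
\begin{enumerate}
\item It is regular except above $a_1,\ldots,a_r$.
\item The product $\delta\Phi$ vanishes at all points above $a_1,\ldots,a_r$.
\item It equals $1$ at the marked point, and $0$ at the other points above $0$.
\end{enumerate}
Moreover, its translates $\Phi g$ generate $\cB_\kappa$ over $\kappa(x,t)$.
\end{lemma}

\begin{proof}
First work over $\kappa((t))$. Each $\delta\Phi g$ is a section of
$\cA(r\infty)$, so $\Phi g$ is a rational function on the cover. The function
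$w_i^{j/\gamma}$ has exponent $-j/\gamma\in(-1,0]$ at $a_i$, and exponent
$j/\gamma\in[0,1)$ at $b_i$. Hence the vector bundle of functions satisfying
(1) and (2) is given by $W_i\OO[G]$ near these two points. This is the same as
$\sum_g\OO\cdot \Phi g$, because $W_i^{-1}\Phi$ is regular there and congruent
to $1$ modulo $t$. So the $\Phi g$ form a global basis of the bundle. A global
section is therefore determined by its values above $0$, and $\Phi$ is the
unique solution of (1)--(3). These conditions are linear and defined over
$F_\kappa$, so $\Phi\in\cB_\kappa$.

Let $\cB'$ be the subalgebra generated by the $\Phi g$. Its ring of invariants
lies between $\kappa(t)(x)$ and $F_\kappa(x)$, so it is $F'(x)$ for a field
$\kappa(t)\subseteq F'\subseteq F_\kappa$. The map
$\cB'\otimes_{F'}F_\kappa\to\cB_\kappa$ is onto, since the $\Phi g$ are a
basis. It is an isomorphism, since $\cB'$ has dimension at most $\gamma$ over
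its invariants. Thus the torsor descends to $F'$ together with $\Phi$, and by
(3) so does the marked point. The generic point $\Spec F_\kappa\to H$ then
factors through $\Spec F'$, which forces $F'=F_\kappa$ and $\cB'=\cB_\kappa$.
\end{proof}

Since $B$ contains $A$, we obtain
\begin{equation}\label{eq:B}
B\otimes_K\bar K=\prod\cB_{\bar K}
\end{equation}
where the product is over the points of $A$. In particular,
$\dim B\le\gamma^{2r}\dim A$.

\begin{lemma}\label{lemma:degree}
The series $\Phi\in A^G[[x,t]]$ is a root of a nonzero polynomial in
$K[x,t,y]$ of degree at most $S^c$.
\end{lemma}

\begin{proof}
Such a polynomial is a linear relation among finitely many of the series
$x^it^j\Phi^m$. Its existence is not affected by extending the field of
coefficients. A relation over $\Frac\fo$ can be scaled so that it reduces to a
nonzero relation over $\bar K$, and the relations for the various points of
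$A$ can be multiplied together. So it is enough to treat one point of $A$, and
to work over $\C$.

We begin by finding a basis of $\cB_\C$ of polynomial size. This algebra is
unramified over the $(x,t)$-plane outside of the lines $x=a_i$, the lines
$x=b_i$, and the lines on which $t$ is $0$ or one of \eqref{eq:times}. There
are $\lambda=O(r^2)$ of these. Let $l$ be the product of their equations. Let
$f:Y\to\PP^2$ be a desingularization of the normalization of $\PP^2$ in
$\cB_\C$. By Koll\'ar's vanishing theorem \cite[thm 2.1]{kollar},
$H^i(\PP^2,f_*\omega_Y(j))=0$ for $i,j>0$. So $f_*\omega_Y(3)$ is globally
generated by Mumford's theorem \cite[thm 1.8.3]{laz}. Choose global sections
which form a basis at the generic point, and view them as $2$-forms with at
most a triple pole along the pullback of the line at infinity. On dividing
them by $dx\wedge dt$, we get functions whose poles are bounded by the
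ramification divisor. On multiplying these by $l$, we get a basis $u_i$ of
$\cB_\C$ consisting of elements of weight at most $\lambda+1$, in the sense of
the proof of lemma~\ref{lemma:series}. The traces of the $u_i$, $u_iu_j$ and
$u_iu_ju_m$ are polynomials of degree at most $3(\lambda+1)$. Therefore the
multiplication table, the discriminant $\Delta$, and the dual basis $u_i^\vee$
have polynomial size.

By lemma~\ref{lemma:generate}, $\Tr(\delta\Phi u_i)$ lies in $\C(t)[x]$, and
has degree at most $r+\lambda+1$ in $x$. So $\Phi$ lies in the $\C(t)$-span
$V$ of the elements
$$x^ju_i^\vee/\delta,\qquad 0\le j\le r+\lambda+1$$
An element of $V$ can only have poles above infinity and the zeros of
$\delta\Delta$. So by lemma~\ref{lemma:closure} and remark~\ref{rmk:char0},
conditions (1) and (2) of lemma~\ref{lemma:generate} form a linear system on
$V$ of polynomial size. Condition (3) says that the image in the fibre over
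$x=0$ is a certain idempotent. This fibre is an \'etale $\C(t)$-algebra of
polynomial size. An idempotent is algebraic over $\C$, so it has polynomial
size by the proof of lemma~\ref{lemma:pi0}. Altogether, $\Phi$ is the unique
solution of a linear system of polynomial size over $\C(t)$. By Cramer's rule
it has polynomial size, and hence so does its characteristic polynomial.
\end{proof}

It remains to see what happens as $t\to\infty$. Let $\bar H$ be the
normalization of $\PP^1_\fo$ in $H$. The sections removed from $\PP^1_\fo$ are
disjoint, and $\deg H<p$. So by Abhyankar's lemma \cite[exp XIII \S5]{sga1},
$\bar H$ is smooth and proper over $\fo$, and the preimage of $t=\infty$ is a
disjoint union of sections. We call these the cusps. Each cusp has a formal
parameter $z$ with $z^e=1/t$ for some $e$. Since $\fo$ is strictly henselian,
the components of $\bar H$, $\bar H_{\bar K}$ and $\bar H_\C$ correspond
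bijectively. Let $U=\A^1_\fo-\{a_1,\ldots,a_r\}$.

\begin{lemma}\label{lemma:cusp}
At each cusp $\xi$, the torsor $\cP$ extends across $U\times\{z=0\}$, and so
it restricts to a framed torsor $Q_\xi$ on $U$. Every framed torsor on
$U_{\bar K}$ is the reduction of some $Q_\xi$, where $\xi$ is on the component
of $\bar H$ containing $\sigma$ for a suitable choice of $(g_1,\ldots,g_r)$.
\end{lemma}

\begin{proof}
In the regular scheme $U\times\Spec\fo[[z]]$, the divisor $x=b_i$ has the
equation $z^e(x-a_i)=\nu_i$. It meets neither $z=0$ nor $x=0$, so we may
remove it. By Abhyankar's lemma, $\cP$ is given \'etale locally along $z=0$ by
extracting a root of $z$, whose order is the ramification index. This index is
$1$, because $\cP$ is trivial along $x=0$. This proves the first statement.

The Hurwitz scheme of $U$ is finite \'etale over $\fo$, so the framed torsors
on $U$, $U_{\bar K}$ and $U_\C$ are the same. We can therefore check the second
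statement over $\C$. Choose $t_0\in\C^*$ so that the parallel rays
$a_i+\R_{\ge0}t_0$, $1\le i\le r$, are disjoint and miss $0$. Since the
$\nu_i$ are positive, the segments $[a_i,b_i]$ lie on these rays for all
$t\in\R_{>0}t_0$. The principal branch of $w_i^{1/\gamma}$ is defined off the
$i$th segment. Take the torsor which is trivial off the segments, and is given
by \eqref{eq:patch} near the $i$th one. As $t$ moves along $\R_{>0}t_0$, this
gives a path in $H(\C)$.

For $t$ near $0$, the same formulas define a finite analytic cover of the
product of $\PP^1$ with a disc, and its completion along $t=0$ is $\cA$. So
the path lies on the component containing $\sigma$. As $t\to\infty$, the path
tends to a cusp $\xi$, and $Q_\xi$ is obtained by cutting the trivial torsor
along the rays and regluing. The complement of the rays is simply connected,
so $\pi_1(U(\C),0)$ is freely generated by $r$ loops, each of which crosses
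one ray once. The monodromy of $Q_\xi$ on the $i$th loop is $g_i^m$, where $m$
is prime to $\gamma$ and depends only on $\zeta\in\C$. Since $g\mapsto g^m$ is
a permutation of $G$, all framed torsors are obtained.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:covers}]
Apply lemma~\ref{lemma:series} to the algebra $A^G$, taking the $\Phi g$ and a
basis of $A$ as generators. Its hypotheses hold by \eqref{eq:B},
lemma~\ref{lemma:degree} and lemma~\ref{lemma:Phi}. This constructs $B$ as an
$A$-algebra. It also gives the action of $G$, which permutes the generators.
Now form the $K(x)$-scheme
$$Y=(\Spec B)|_{t=\infty}$$
By \eqref{eq:B} and lemma~\ref{lemma:cusp}, the part of $Y\otimes\bar K$ over
$\eta$ is a disjoint union of generic fibres of torsors on $U_\eta$, and every
torsor appears. The torsors are indexed by the points of
$\Omega_0=\pi_0(Y/G)$. Set
$$\Omega=Y|_{x=0},\qquad P=Y\times_{\Omega_0}\Omega$$
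and take the diagonal as the section. These constructions are polynomial by
the results of the first section.
\end{proof}

\section{Background on cylindrical decompositions}

By a {\em cell} in $\A^n$ we mean the top of a tower
$$C=C_n\to C_{n-1}\to\ldots\to C_0=\Spec k$$
where $C_i\subseteq C_{i-1}\times\A^1$ is defined either by $\delta_i=0$ or by
$\delta_i\ne0$, for a monic polynomial $\delta_i\in\OO(C_{i-1})[x_i]$ with
invertible discriminant. We allow $\delta_i=1$. The $i$th step is called
closed or open accordingly. The cell has degree at most $D$ if each $\delta_i$
is given as a quotient of two polynomials of degree at most $D$, with the
denominator a unit on $C_{i-1}$. The next lemma is a form of the decomposition
of Thomas \cite{thomas}. We include a proof for the sake of the bounds.

\begin{lemma}\label{lemma:cells}
Let $X=\{f_1=\ldots=f_s=0,\ h\ne0\}\subseteq\A^n$, where $s$ and the degrees
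are at most $d$, and $d\ge2$. If $p>d^c$, then a partition of $X$ into at most
$2^{d^c}$ cells of degree at most $d^c$ can be found in
$2^{d^c}(\log q)^c$ bit operations.
\end{lemma}

\begin{proof}
We use induction on $n$, the case of $\A^0$ being trivial. Given
$a\in\bar k^{n-1}$, substitute it for the first $n-1$ variables. The fibre of
$X$ over $a$ can be found as follows. If $h$ becomes zero, the fibre is empty.
If not, and all the $f_i$ become zero, the fibre is $\{\delta\ne0\}$, where
$\delta=h/\gcd(h,h')$. Otherwise it is $\{\delta=0\}$, where
$$f=\gcd(f_1,\ldots,f_s),\qquad \delta=f/\gcd(f,f'h)$$
In both cases $\delta$ is separable, because $p>d$, and we scale it to be
monic. Each greatest common divisor or quotient can be read off from the
echelon form of a matrix with $d^{O(1)}$ entries, which are coefficients of
the polynomials concerned. So the whole computation consists of a bounded
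number of eliminations.

Now treat $a$ as an indeterminate, and branch whenever a coefficient or a
minor has to be compared with zero. A branch involves $d^{O(1)}$ comparisons,
each for a polynomial in $a$ of degree $d^{O(1)}$. The points $a$ which follow
a given branch form a set $X'\subseteq\A^{n-1}$ of the same type as $X$, and
these sets partition $\A^{n-1}$. On $X'$, the polynomial $\delta$ is given by
one formula of degree $d^{O(1)}$, whose denominator does not vanish. It
remains to partition each $X'$ into cells.
\end{proof}

A cell $C_i$ is \'etale over the affine space whose coordinates are the $x_j$
belonging to the open steps. Let $K_i$ be the function field of this space,
and $E_i$ the \'etale $K_i$-algebra of rational functions on $C_i$. Then $E_i$
is $E_{i-1}[x_i]/(\delta_i)$ for a closed step, and
$E_{i-1}\otimes K_{i-1}(x_i)$ for an open step. So for a cell of degree at
most $D$, the algebra $E_i$ has dimension at most $D^i$, and it can be
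constructed polynomially in $D$.

\section{Direct images}

Let $\ell\ne p$ be a prime, and let $\pi:C_i\to C_{i-1}$ be a step of a cell.
Given a locally constant sheaf $L$ of finite dimensional $\F_\ell$-vector
spaces on $C_i$, and a finite extension $k'$ of $k$, put
$$\Sigma(C_i,L)=\sum_{y\in C_i(k')}\Tr(\Fr_y\mid L_{\bar y})\in\F_\ell$$
where $\Fr_y$ is the arithmetic Frobenius of $k'$.

\begin{lemma}\label{lemma:trace}
Suppose that $L$ has rank at most $m$, that $p>\ell^m$, and let
$r=\deg\delta_i$. Then the sheaves $R^j\pi_*L$ are locally constant of rank at
most $m\max(r,1)$, and
$$\Sigma(C_i,L)=
\begin{cases}
\Sigma(C_{i-1},\pi_*L)&\text{for a closed step,}\\
\#k'\cdot\big(\Sigma(C_{i-1},\pi_*L)-\Sigma(C_{i-1},R^1\pi_*L)\big)
&\text{for an open step.}
\end{cases}$$
\end{lemma}

\begin{proof}
A closed step is finite \'etale, so that case is clear. In an open step, $C_i$
is the complement in $\PP^1\times C_{i-1}$ of a divisor which is finite
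\'etale over $C_{i-1}$. The sheaf is tamely ramified along it, since $p$ does
not divide the order of $GL_m(\F_\ell)$. Therefore the direct images are
locally constant, and commute with base change
\cite[Th.\ finitude, appendice]{sga45}. The bound on ranks holds because the
tame fundamental group of a fibre has $r$ generators. The formula is the trace
formula modulo $\ell$ \cite[Rapport, thm 3.2]{sga45} for $L^\vee$ on each
fibre, combined with the duality $H^j_c(L^\vee)=H^{2-j}(L)^\vee(-1)$.
\end{proof}

We only keep track of a sheaf at the generic points. Its restriction to
$\Spec E_i$ is a finite \'etale $E_i$-scheme with an addition law, which we
call the {\em generic fibre}.

\begin{prop}\label{prop:direct}
Let $D$ bound $\deg\delta_i$, the rank of $L$, and the dimensions of $E_{i-1}$
and $E_i$. Let $S\ge\ell^{4D^3}$ bound the sizes of $E_{i-1}$, $\delta_i$ and
the generic fibre of $L$. Then the generic fibres of $\pi_*L$ and $R^1\pi_*L$
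can be constructed polynomially in $S$.
\end{prop}

\begin{proof}
Write $K,E,\delta,x$ for $K_{i-1},E_{i-1},\delta_i,x_i$, let $r=\deg\delta$,
and denote the generic fibre by $L$ again. Suppose that $Y$ is a finite
\'etale $K$-scheme of polynomial size and degree at most $D\ell^D$, and that
$m\le D$. Then $Y^m$ has degree at most $S$, and its structure constants are
products of $m$ structure constants of $Y$. So $Y^m$, and the evaluation map
$Y^m\times\{1,\ldots,m\}\to Y$, can be constructed polynomially.

For a closed step, take the tuples in $L^r$ whose entries lie over the $r$
distinct points of one fibre of $\Spec E_i\to\Spec E$. Identify two tuples if
they have the same entries, and add entries which lie over the same point.
This gives $\pi_*L$, and lemma~\ref{lemma:sets} applies.

Now consider an open step. After translating $x$ by one of the integers
$0,\ldots,D^2$, we can assume that $\delta(0)$ is a unit. Let $L_0=L|_{x=0}$.
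Over a point $\eta$ of $E$, the group $\Pi=\pi_1(U_\eta,0)$ acts on $L_0$. Let
$Z$ be the space of cocycles $\Pi\to L_0$, which is the first cohomology of
$U_\eta$ relative to $0$. We have a Galois equivariant exact sequence
\begin{equation}\label{eq:Z}
0\to H^0(U_\eta,L)\to L_0\xrightarrow{\partial}Z\to H^1(U_\eta,L)\to0
\end{equation}
So by lemma~\ref{lemma:sets}, it suffices to construct $Z$ as an $E$-scheme,
along with its addition law and the map $\partial$.

Let $V=\F_\ell^D$ and $G=V\rtimes GL(V)$. We write elements of $G$ as
$g=(v_g,\rho_g)$. The order of $G$ is at most $\ell^{2D^2}$, so
theorem~\ref{thm:covers} can be applied to get $\Omega$ and $P$. Let
$e_\omega$ be the marked point of $P_\omega$. The monodromy
$\chi_\omega:\Pi\to G$ is defined by $\tau e_\omega=e_\omega\chi_\omega(\tau)$,
and every homomorphism from $\Pi$ to $G$ is some $\chi_\omega$. If $Y$ is a
fibre product over $E\otimes K(x)$ of at most three copies of $P$ or $L$,
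write $y\sim y'$ when two points of $Y|_{x=0}$ lie over the same $\eta$ and in
the same $\Pi$-orbit. This means that they have the same image in $\pi_0(Y)$.
So the relation $\sim$ is available by lemma~\ref{lemma:pi0}.

The $E$-scheme $\Hom(V,L_0)$ is a subscheme of $L_0^D$. For each $v\in V$, the
map $\beta\mapsto\beta(v)$ is a sum of at most $D\ell$ projections. Adding a
projection to a morphism changes its matrix by a fixed linear operation of
polynomial size, so these maps can also be constructed polynomially.

Call a point $(\omega,\beta)$ of $\Omega\times_E\Hom(V,L_0)$ compatible, if
for all $g\in G$, $v\in V$ and $y\in L_0$,
$$(e_\omega g,y)\sim(e_\omega,\beta(v))\ \Longrightarrow\ y=\beta(\rho_gv)$$
This says that $\beta$ is $\Pi$-equivariant, when $\Pi$ acts on $V$ through
the linear part of $\chi_\omega$. A compatible pair determines a cocycle
$$\psi_{\omega,\beta}(\tau)=\beta(v_{\chi_\omega(\tau)})$$
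Every cocycle arises in this way: identify $V$ with the sum of $L_0$ and a
trivial module, and let $\beta$ be the projection. The map
$(\omega,\beta)\mapsto\psi_{\omega,\beta}$ is canonical, so it commutes with
the Galois action. Given three compatible pairs over the same $\eta$, the
equation $\psi_1+\psi_2=\psi_3$ holds if and only if, for all
$g_1,g_2,g_3\in G$,
$$(e_{\omega_1}g_1,e_{\omega_2}g_2,e_{\omega_3}g_3)\sim
(e_{\omega_1},e_{\omega_2},e_{\omega_3})\ \Longrightarrow\
\beta_1(v_{g_1})+\beta_2(v_{g_2})=\beta_3(v_{g_3})$$
The equation $\psi_1=\psi_3$ is expressed by omitting the second pair.
Finally, $\psi_{\omega,\beta}=\partial y$ if and only if, for all $g$ and $y'$,
$$(e_\omega g,y')\sim(e_\omega,y)\ \Longrightarrow\ \beta(v_g)=y'-y$$
These formulas have bounded length. So lemma~\ref{lemma:sets} yields $Z$ as a
quotient of the scheme of compatible pairs, and it yields the addition and
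$\partial$ from their graphs.
\end{proof}

\section{Zeta functions}

We can now state the principal result.

\begin{thm}\label{thm:main}
For each $n$, there is a constant $c$ and a deterministic algorithm with the
following property. Given a finite field $\F_q$, an integer $d\ge 2$, and
polynomials $f_1,\ldots,f_s\in\F_q[x_1,\ldots,x_n]$ of degree at most $d$, it
computes the zeta function of $X=\{f_1=\ldots=f_s=0\}$ in at most
$$s\,(2\log q)^{d^c}$$
bit operations.
\end{thm}

The proof treats large and small characteristics separately, after two
reductions. First, we replace the $f_j$ by a basis of their span, so that
$s\le(d+1)^n$. This accounts for the factor $s$. Second, over $\bar k$ the set
$X$ is cut out by $n+1$ general linear combinations of the $f_j$. So by Katz's
bound \cite[cor.\ of thm 1]{katz}, the sum of its compactly supported Betti
numbers is at most
$$b=6\cdot2^{n+1}((n+1)d+3)^{n+1}$$
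This bounds the degrees of the numerator and denominator of $Z(X,T)$. The zeta
function can therefore be recovered, by linear algebra over $\Q$, from the
numbers
$$N_i=\#X(\F_{q^i}),\qquad 1\le i\le 2b$$

\begin{prop}\label{prop:modl}
If $\ell$ is a prime and $p>\ell^{d^c}$, then $N_1,\ldots,N_{2b}$ can be
computed modulo $\ell$ in $\ell^{d^c}(\log q)^c$ bit operations.
\end{prop}

\begin{proof}
By lemma~\ref{lemma:cells}, it is enough to treat a cell $C$ of degree at most
$D_0$, where $D_0$ is a power of $d$. Let $D=D_0^n$. Start with the constant
sheaf $\F_\ell$ on $C$, and take direct images down the tower. All of the
ranks are at most $D$ by lemma~\ref{lemma:trace}. We arrive at a list of at
most $2^n$ finite \'etale $\F_\ell$-vector space schemes $L$ over $k$, with
signs, such that for every $i$
$$\#C(\F_{q^i})\equiv q^{ia}\sum_L\pm\Tr(\Fr^i\mid L(\bar k))\pmod\ell$$
where $a$ is the number of open steps. Each $L$ is produced by $n$
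applications of proposition~\ref{prop:direct}. Since $n$ is fixed, its
construction is polynomial in $\ell^{4D^3}$. This gives the stated bounds on
the time and on $p$.

It remains to find the characteristic polynomial of $\Fr$ on $L(\bar k)$. The
endomorphism $\Fr$ of $L$ is given by the $q$th power map of $\OO(L)$, which
is computed by repeated squaring. For each monic irreducible $Q\in\F_\ell[T]$
of degree at most $D$, form the endomorphism $Q(\Fr)^D$ by using the addition
law. The degree of its kernel is $\ell^{m\deg Q}$, where $m$ is the
multiplicity of $Q$ in the characteristic polynomial. There are fewer than
$\ell^{D+1}$ polynomials to try, and all the matrices have entries in $k$.
\end{proof}

\begin{lemma}\label{lemma:small}
For any $p$, the numbers $N_1,\ldots,N_{2b}$ can be computed in
$(pd\log q)^c$ bit operations.
\end{lemma}

\begin{proof}
For a single equation, this is the theorem of Lauder and Wan
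\cite[thm 1]{lw}. By inclusion-exclusion, a system of $m$ equations reduces to
$2^m-1$ single equations of degree at most $md$. So the lemma holds for
systems of $O(\log d)$ equations.

In general, let $k'$ be the smallest extension of $k$ with at least $sd^n$
elements. If $k'\ne k$, it can be found by exhaustive search. Fix a set of
$sd^n$ elements $\lambda\in k'$, and put $f_\lambda=\sum_j\lambda^{j-1}f_j$.
An irreducible variety not contained in $X$ lies in $\{f_\lambda=0\}$ for at
most $s-1$ values of $\lambda$. An intersection of at most $n$ of these
hypersurfaces has at most $d^n$ components by B\'ezout's theorem. So we can
choose $\lambda_0,\ldots,\lambda_n$ successively in our set, in such a way
that $f_{\lambda_0},\ldots,f_{\lambda_n}$ cut out $X$. For an arbitrary tuple
$(\lambda_0,\ldots,\lambda_n)$, the coordinates of the $f_{\lambda_j}$ in a
basis of $k'/k$ form a system of $O(\log d)$ equations over $k$. Its zero set
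always contains $X$, and it equals $X$ for some tuple. Therefore $N_i$ is the
minimum of the point counts of these polynomially many systems.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
We have $0\le N_i\le q^{2nb}$. By Chebyshev's estimate, there is an
$\ell_0=O(b\log q)$ such that the product of the primes up to $\ell_0$ exceeds
this bound. Let $c$ be the constant of proposition~\ref{prop:modl}. If
$p>\ell_0^{d^c}$, apply the proposition to each prime $\ell\le\ell_0$, and use
the Chinese remainder theorem. Otherwise, apply lemma~\ref{lemma:small}. In
either case, the time is bounded by a fixed power of $\ell_0^{d^c}$. This is
at most $(2\log q)^{d^c}$ after enlarging $c$.
\end{proof}

\begin{cor}\label{cor:slow}
Let $c$ be the constant of theorem~\ref{thm:main}. If $d\le(\log q)^{1/(2c)}$,
then $Z(X,T)$ can be computed in $s\exp(O((\log q)^{2/3}))$ bit operations.
\end{cor}

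For larger degrees, the input is long enough that the $p$-adic method becomes
subexponential. So the two ranges fit together.

\begin{thm}\label{thm:subexp}
For each $n$, there is an $\epsilon>0$ and a deterministic algorithm which
computes the zeta function of a closed subset of $\A^n$ or $\PP^n$ over
$\F_q$, defined by $s$ equations of degree at most $d$, in
$$s\exp\big(O(\Lambda^{1-\epsilon})\big)$$
bit operations, where $\Lambda=d^n\log q$.
\end{thm}

\begin{proof}
Projective space is a disjoint union of $n+1$ linear subspaces of $\A^n$, so
we only need to consider the affine case, and we may assume that $d\ge2$. Let
$c$ be the constant of theorem~\ref{thm:main}, and put
$$\epsilon=\min\Big(\frac13,\frac{n}{n+2c}\Big)$$
If $d\le(\log q)^{1/(2c)}$, then corollary~\ref{cor:slow} gives the result.
Otherwise, we have $\Lambda\ge(\log q)^{1+n/(2c)}$, and hence
$\log p\le\Lambda^{1-\epsilon}$. The algorithm of lemma~\ref{lemma:small} then
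takes time $(p\Lambda)^{O(1)}=\exp(O(\Lambda^{1-\epsilon}))$.
\end{proof}

\begin{thebibliography}{SGA4h}

\bibitem[AH]{ah} L. Adleman, M.-D. Huang, {\em Counting points on curves and
abelian varieties over finite fields,} J. Symbolic Comput. 32 (2001), 171--189.

\bibitem[B]{bareiss} E. Bareiss, {\em Sylvester's identity and multistep
integer-preserving Gaussian elimination,} Math. Comp. 22 (1968), 565--578.

\bibitem[C]{couveignes} J.-M. Couveignes, {\em Boundary of Hurwitz spaces and
explicit patching,} J. Symbolic Comput. 30 (2000), 739--759.

\bibitem[SGA4h]{sga45} P. Deligne et al., {\em Cohomologie \'etale
(SGA $4\frac12$),} Springer LNM 569 (1977).

\bibitem[EC]{ec} B. Edixhoven, J.-M. Couveignes (eds.), {\em Computational
aspects of modular forms and Galois representations,} Ann. of Math. Studies
176, Princeton (2011).

\bibitem[F]{fried} M. Fried, {\em Introduction to modular towers,} Contemp.
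Math. 186 (1995), 111--171.

\bibitem[EGA3]{ega3} A. Grothendieck, {\em \'El\'ements de g\'eom\'etrie
alg\'ebrique III, premi\`ere partie,} Inst. Hautes \'Etudes Sci. Publ. Math.
11 (1961).

\bibitem[SGA1]{sga1} A. Grothendieck et al., {\em Rev\^etements \'etales et
groupe fondamental,} Springer LNM 224 (1971).

\bibitem[Hb]{harbater} D. Harbater, {\em Galois coverings of the arithmetic
line,} Number theory (New York, 1984--1985), Springer LNM 1240 (1987),
165--195.

\bibitem[Hv]{harvey} D. Harvey, {\em Computing zeta functions of arithmetic
schemes,} Proc. Lond. Math. Soc. 111 (2015), 1379--1401.

\bibitem[HI]{hi} M.-D. Huang, D. Ierardi, {\em Counting points on curves over
finite fields,} J. Symbolic Comput. 25 (1998), 1--21.

\bibitem[J]{jin} J. Jin, {\em Computation of \'etale cohomology on curves in
single exponential time,} J. Th\'eor. Nombres Bordeaux 32 (2020).

\bibitem[Ka]{katz} N. Katz, {\em Sums of Betti numbers in arbitrary
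characteristic,} Finite Fields Appl. 7 (2001), 29--44.

\bibitem[Ko]{kollar} J. Koll\'ar, {\em Higher direct images of dualizing
sheaves I,} Ann. of Math. 123 (1986), 11--42.

\bibitem[LW]{lw} A. Lauder, D. Wan, {\em Counting points on varieties over
finite fields of small characteristic,} Algorithmic number theory, MSRI Publ.
44 (2008), 579--612.

\bibitem[La]{laz} R. Lazarsfeld, {\em Positivity in algebraic geometry I,}
Springer (2004).

\bibitem[Le]{levrat} C. Levrat, {\em Computing the cohomology of constructible
\'etale sheaves on curves,} arXiv:2306.03283.

\bibitem[MO]{mo} D. Madore, F. Orgogozo, {\em Calculabilit\'e de la
cohomologie \'etale modulo $\ell$,} Algebra Number Theory 9 (2015), 1647--1739.

\bibitem[N]{nori} M. Nori, {\em Constructible sheaves,} Algebra, arithmetic
and geometry (Mumbai, 2000), Tata Inst. Fund. Res. (2002), 471--491.

\bibitem[P]{pila} J. Pila, {\em Frobenius maps of abelian varieties and
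finding roots of unity in finite fields,} Math. Comp. 55 (1990), 745--763.

\bibitem[RW]{rw} M. Romagny, S. Wewers, {\em Hurwitz spaces,} S\'emin. Congr.
13, Soc. Math. France (2006), 313--341.

\bibitem[SV]{sv} N. Saxena, M. Venkatesh, {\em Counting points on surfaces in
polynomial time,} arXiv:2511.05272.

\bibitem[S]{schoof} R. Schoof, {\em Elliptic curves over finite fields and the
computation of square roots mod $p$,} Math. Comp. 44 (1985), 483--494.

\bibitem[T]{thomas} J. M. Thomas, {\em Differential systems,} AMS Colloq.
Publ. 21 (1937).

\bibitem[W]{wan} D. Wan, {\em Algorithmic theory of zeta functions over finite
fields,} Algorithmic number theory, MSRI Publ. 44 (2008), 551--578.

\end{thebibliography}
\end{document}
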